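\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\OO{{\mathcal O}}
\def\I{{\mathcal I}}
\def\m{{\mathfrak m}}
\def\e{{\mathrm e}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Tr}{Tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[The optimal constant in Nakamaye's inequality]{The optimal constant in Nakamaye's inequality for Seshadri constants of abelian varieties}
\author{Claude}
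\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Seshadri constant of a polarized abelian variety $(A,L)$ is at least the minimum of $h^0(B,L)^{1/\dim B}$ over the non-zero abelian subvarieties $B$, and we describe the case of equality. This is the optimal form of an inequality of Nakamaye, and it holds in every characteristic. It follows from a bound for the multiplicity of a curve in terms of the degree of its sum map. For simple abelian varieties of large dimension we gain a further factor close to $\e/2$, and we show that no factor larger than $\e\log 2$ is possible.
\end{abstract}

\maketitle
\setlength{\parskip}{.1 in}

\section*{Introduction}

In \cite{nak} M. Nakamaye proved that the Seshadri constant of a polarized complex abelian variety can be small only if some abelian subvariety has small degree. Here we find the best constant in his inequality. The method is different from his, and it works over any algebraically closed field.

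Let $L$ be an ample line bundle on a $g$-dimensional abelian variety $A$, so that $h^0(L)=\chi(L)=(L^g)/g!$. The Seshadri constant of $L$ is
\[\varepsilon(L)=\inf_\Gamma\frac{L\cdot \Gamma}{\mult_0\Gamma}\>,\]
where $\Gamma$ runs over the integral curves through the origin. We will compare it with the number
\[\lambda(L)=\min_{B}\>\chi(L_{|B})^{1/\dim B},\]
where $B$ runs over the non-zero abelian subvarieties of $A$, including $A$ itself. Nakamaye's result (\cite[Lemma 3.3]{nak}, see also \cite{ohta}) states that, over $\mathbb C$, a curve $\Gamma$ generating $A$ satisfies
\begin{equation}\label{nakamaye}
\frac{L\cdot \Gamma}{\mult_0\Gamma}\>\ge\>\frac{(L^g)^{1/g}}{g}\>=\>\frac{(g!)^{1/g}}{g}\,\chi(L)^{1/g}.
\end{equation}
The coefficient $(g!)^{1/g}/g$ decreases to $1/\e$. Hence $\varepsilon(L)\ge c\,\lambda(L)$ holds in all dimensions with $c=1/\e$, and elliptic curves show that it fails for $c>1$. This leaves the problem of finding the best constant $c$. For surfaces the answer is $c=1$, because Bauer and Szemberg \cite[Thm A.1(b)]{bauer} proved that $\varepsilon(L)\ge\frac{\sqrt 7}{2}\chi(L)^{1/2}$ unless $\varepsilon(L)$ is computed by an elliptic curve. We show that the answer is the same in all dimensions.

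To state the result, let
\[c_g=\frac{g}{\bigl(1\cdot 3\cdot 5\cdots(2g-1)\bigr)^{1/g}}\>.\]
We have $c_1=1$, $c_g\ge c_2=2/\sqrt3$ for $g\ge 2$, and $c_g\to \e/2=1.359\ldots$ as $g\to\infty$.

\begin{theoremalpha}\label{main}
Let $L$ be an ample line bundle on a $g$-dimensional abelian variety $A$ over an algebraically closed field.

\noindent\emph{(1) (Theorem \ref{curves})} If $\Gamma$ is an integral curve through the origin which generates $A$, then
\[\frac{L\cdot \Gamma}{\mult_0\Gamma}\ge c_g\,\chi(L)^{1/g}.\]

\noindent\emph{(2) (Corollary \ref{optimal})} We have
\[\varepsilon(L)\ge\lambda(L),\]
with equality if and only if $A$ contains an elliptic curve of degree $\lambda(L)$. Moreover, if $\varepsilon(L)<\frac{2}{\sqrt3}\lambda(L)$ then $\varepsilon(L)$ is the degree of an elliptic curve.

\noindent\emph{(3) (Corollary \ref{reduction})} If $\varepsilon(L)<c_g\,\chi(L)^{1/g}$ then $\varepsilon(L)=\varepsilon(L_{|B})$ for a proper abelian subvariety $B$.
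\end{theoremalpha}

Equality in (2) occurs in every dimension and for every integer value of $\lambda(L)$ (Example \ref{products}). Item (1) improves (\ref{nakamaye}) for all $g\ge2$, by a factor tending to $\e^2/2$. For $g=2$ the constant of Bauer and Szemberg is better than $c_2$. Item (3) strengthens a theorem of Ohta \cite[Thm 1.3]{ohta}, who reached the same conclusion over $\mathbb C$ under the hypothesis $\varepsilon(L)<(L^g)^{1/g}/g$.\footnote{Two other kinds of lower bounds have been studied. Lazarsfeld \cite{laz} and Bauer \cite{bauer} obtained much larger ones for \emph{very general} complex polarized abelian varieties. Debarre \cite{deb2} and Lozovanu \cite{loz} studied bounds which do not depend on the degree.}

Nakamaye's argument differentiates sections of high powers of $L$, in the spirit of \cite{ekl}. We work instead with the curve alone, and the polarization enters only at the end. The main point is the following statement.

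\begin{theoremalpha}\label{intro-sum} \emph{(Theorem \ref{sum})}
Let $\Gamma$ be an integral curve generating a $g$-dimensional abelian variety $A$, with multiplicity $m\ge1$ at the origin. Let $C$ be its normalization and let $\delta$ be the degree of the sum map from the $g$-th symmetric product of $C$ to $A$. Then
\[m^g\le 1\cdot3\cdot5\cdots(2g-1)\cdot\delta .\]
\end{theoremalpha}

To see why a bound of this shape is plausible, suppose that $\Gamma$ has $m$ smooth branches at the origin. The fibre of the sum map over the origin contains all effective divisors of degree $g$ supported on the corresponding $m$ points of $C$. If this fibre is finite we get $\delta\ge m^g/g!$. However the fibre can be infinite, and then this inequality can fail. We handle the excess components by considering all symmetric products at once. The Segre numbers of their fibres over the origin satisfy a difference inequality (Proposition \ref{recursion}), whose coefficient is controlled by a version of Clifford's theorem. Summing this inequality gives Theorem \ref{intro-sum}. This occupies Sections 2 and 3, and Theorem \ref{main} is deduced in Section 4.

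\noindent{\bf The constant in large dimension. } Since equality in Theorem \ref{main}(2) comes only from elliptic curves, one can also ask how far $c_g$ is from the best constant for curves generating a $g$-dimensional abelian variety. Hyperelliptic Jacobians have $\varepsilon(\Theta)=2g/(g+1)$ (\cite{laz}, \cite[Thm 7]{deb2}), which might suggest the asymptotic value $2$. In fact some of their quotients have a smaller ratio, governed by the number $\e\log2=1.884\ldots$, and this number is the exact asymptotic answer for curves of the least possible genus.

\begin{theoremalpha}\label{intro-jac} Assume that the ground field is $\mathbb C$.

\noindent\emph{(1) (Theorem \ref{binomial}, Corollary \ref{elog2})} In the setting of Theorem \ref{intro-sum}, assume that $C$ has genus $g$. Then $\delta\ge\sum_{i=0}^g\binom{m-1}{i}$, and for every ample line bundle $L$
\[\frac{L\cdot \Gamma}{\mult_0\Gamma}\ge(4g)^{-1/g}\,(\e\log 2)\,\chi(L)^{1/g}.\]

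\noindent\emph{(2) (Example \ref{hyperelliptic})} For every $g\ge2$ there is a simple $g$-dimensional polarized abelian variety with $\varepsilon(L)<(\e\log2)\,\chi(L)^{1/g}$.
\end{theoremalpha}

Thus for large $g$ the best constant in Theorem \ref{main}(1) lies between $\e/2-o(1)$ and $\e\log 2$. We do not determine it (see Remark \ref{open}).

\section{Notation and background material}

The ground field is algebraically closed, of arbitrary characteristic unless otherwise stated. We fix an abelian variety $A$ of dimension $g\ge1$ and denote by $\m_0$ the ideal sheaf of the origin. We denote by $\widetilde A$ the blow-up of $A$ at the origin and by $P\cong\mathbb P^{g-1}$ the exceptional divisor. The symbol $\e$ denotes the base of natural logarithms, and $(2g-1)!!=1\cdot3\cdots(2g-1)$.

In Sections 2 and 3 we fix an integral curve $\Gamma\subset A$ through the origin which \emph{generates} $A$, i.e. is contained in no proper abelian subvariety. We let $f:C\rightarrow A$ be its normalization and write the scheme-theoretic fibre over the origin as a divisor:
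\[f^{-1}(0)=\sum_p m_p\,p,\qquad m:=\sum_pm_p=\mult_0\Gamma .\]
Let $(J,\Theta)$ be the Jacobian of $C$. We use a point of $f^{-1}(0)$ as base point for the Abel-Jacobi maps. Then $f$ factors through a surjective homomorphism $u:J\rightarrow A$.

We will use the following standard facts.

\noindent - \emph{Symmetric products \emph{(\cite[\S3]{milne}, \cite[VII.2]{acgh})}. } The $d$-th symmetric product $C_d$ is smooth and parametrizes the effective divisors of degree $d$. For $p\in C$ the map $i_p:C_{d-1}\rightarrow C_d$, $D\mapsto D+p$, is an isomorphism onto a divisor $X_p$. The pullback of $X_p$ to $C^d$ is $\sum_i\mathrm{pr}_i^*(p)$. Hence the numerical class $x$ of $X_p$ is ample and independent of $p$, and $i_p^*x=x$.

\noindent - \emph{Sum maps. } We let $\sigma_d:C_d\rightarrow A$ be the map $q_1+\cdots+q_d\mapsto f(q_1)+\cdots+f(q_d)$. Clearly
\begin{equation}\label{compatible}
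\sigma_{d+1}\circ i_p=\sigma_d\qquad\hbox{if $f(p)=0$.}
\end{equation}
Since $\Gamma$ generates $A$, the map $\sigma_g$ is surjective. We denote its degree by $\delta$.

\noindent - \emph{The differential of the Abel-Jacobi map \emph{(\cite[\S5]{milne})}. } The cotangent map of $C_d\rightarrow J$ at a divisor $D$ is the restriction map $H^0(\omega_C)\rightarrow H^0({\omega_C}_{|D})$.

\noindent - \emph{Line bundles on abelian varieties \emph{(\cite[\S16]{mumford})}. } The homomorphism $\varphi_L:A\rightarrow\widehat A$ associated to a line bundle $L$ has degree $\chi(L)^2$. If $L$ and $N$ are ample, all roots of the polynomial $t\mapsto\chi(L^t\otimes N)$ are real and negative.

\noindent - \emph{Intersection numbers \emph{(\cite[Ch. 2]{fulton})}. } We only intersect Cartier divisors with cycles on projective varieties, and we use the projection formula freely. A product of nef classes on an integral projective variety has non-negative degree.

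\section{The fibres of the sum maps}

This section contains the two geometric ingredients of the proof. The first one bounds the fixed part of a family of divisors with constant sum. When $A=J$ it amounts to the theorems of Clifford and Riemann-Roch. The proof is the classical dimension count for special divisors (compare \cite{martens}).

\begin{lemma}\label{clifford}
Let $V$ be an integral subvariety of dimension $r$ of a fibre of $\sigma_d$. Let $D_0$ be an effective divisor of degree $b\ge0$ such that $D\ge D_0$ for all $D\in V$. Then
\[d-b\ge r+\min\{r,g\}.\]
\end{lemma}

\begin{proof}
The divisors $D-D_0$ form an $r$-dimensional subvariety of a fibre of $\sigma_{d-b}$, so we can assume that $b=0$. We can also assume that $d<r+g$. We have to prove that $d\ge 2r$.

Let $K$ be the reduced identity component of $\ker u$. The quotient map $J\rightarrow J/K$ is smooth and $\dim J/K=g$. Hence the $1$-forms of $J/K$ pull back to a $g$-dimensional subspace $W\subset H^0(\omega_C)$.\footnote{We pass to $J/K$ because $u$ may be inseparable.} Since $V$ is integral, it is contracted by the composite $C_d\rightarrow J\rightarrow J/K$. So the differential of this map has rank at most $d-r$ at every $D\in V$. This means that the forms of $W$ vanishing on $D$ make up a subspace of dimension at least $g-d+r\ge 1$. Therefore the closed set
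\[\{(D,[\omega])\in V\times\mathbb P(W)\>|\>\mathrm{div}(\omega)\ge D\}\]
has dimension at least $r+(g-d+r-1)$. Its projection to $\mathbb P(W)\cong\mathbb P^{g-1}$ has finite fibres. It follows that $d\ge2r$.
\end{proof}

The second ingredient concerns the scheme structure of the fibre over the origin. For $d\ge1$ the ideal sheaf $\I_d:=\m_0\cdot\OO_{C_d}$ of this fibre is non-zero. Let
\[\pi:Y_d\rightarrow C_d\]
be the normalization of the blow-up of $\I_d$, and let $E_d$ be the effective Cartier divisor defined by $\I_d\cdot\OO_{Y_d}$. The blow-up is the closure of the graph of $C_d\dashrightarrow\widetilde A$. Hence we have a finite morphism $Y_d\rightarrow C_d\times\widetilde A$, and $E_d$ is the pullback of $P$. In particular every irreducible component $F$ of $E_d$ comes with a finite morphism
\begin{equation}\label{finite}
F\rightarrow C_d\times P .
\end{equation}
For $p\in C$ we denote by $b_p(F)$ the largest integer $b$ such that $D\ge bp$ for all $D\in\pi(F)$.

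\begin{lemma}\label{valuation}
Let $d\ge2$, let $F$ be a component of $E_d$, and let $p\in f^{-1}(0)$. Then
\[m_p\,\ord_F(\pi^*X_p)\le b_p(F)\,\ord_F(E_d).\]
\end{lemma}

\begin{proof}
Let $Z$ be the normalized blow-up of the cartesian product $C^d$ along $\I_d\cdot\OO_{C^d}$. The natural map $Z\rightarrow Y_d$ is finite and surjective. We choose a prime divisor $F'\subset Z$ mapping onto $F$. As in (\ref{finite}), $F'$ is finite over $C^d\times P$, so its image there has dimension $d-1$.

Let $R$ be the local ring of $Z$ at the generic point of $F'$, with valuation $w$ and uniformizer $t$, and let $\nu=w(E_d)$. On Cartier divisors pulled back from $Y_d$ the valuation $w$ is a fixed positive multiple of $\ord_F$. Moreover $w(X_p)=\sum_iw(\mathrm{pr}_i^*p)$. The $i$-th summand vanishes unless $\mathrm{pr}_i(F')=\{p\}$, and there are at most $b_p(F)$ such indices. Therefore it is enough to prove that
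\[m_p\,w(\mathrm{pr}_i^*p)\le\nu\qquad\hbox{for all $i$.}\]

Suppose that this fails, say for $i=d$. In particular $\mathrm{pr}_d(F')=\{p\}$. We consider the following $R$-valued points of $A$:
\[z=\sum_{i\le d}f\circ\mathrm{pr}_i,\qquad z'=\sum_{i\le d-1}f\circ\mathrm{pr}_i .\]
Their difference $f\circ\mathrm{pr}_d$ pulls back $\m_0$ to the ideal of valuation $m_pw(\mathrm{pr}_d^*p)\ge\nu+1$. Hence $z$ and $z'$ coincide modulo $t^{\nu+1}$. Let $y_1,\dots,y_g$ be local parameters of $A$ at the origin. Then we can write
\[y_k(z)=t^\nu a_k,\qquad y_k(z')=t^\nu a_k',\qquad a_k\equiv a'_k \pmod t,\]
where the residues $\bar a_k$ are not all zero. It follows that the liftings of $z$ and $z'$ to $\widetilde A$ send the closed point of $\mathrm{Spec}\,R$ to the same point $[\bar a_1:\cdots:\bar a_g]$ of $P$, with values in the residue field of $R$.

Now let $Z'\subset C^{d-1}\times\widetilde A$ be the closure of the graph of the sum map $C^{d-1}\dashrightarrow\widetilde A$. It is irreducible of dimension $d-1$ and it is not contained in $C^{d-1}\times P$. So $T:=Z'\cap(C^{d-1}\times P)$ has dimension at most $d-2$. The first $d-1$ projections, together with the lifting of $z'$, define a morphism $\mathrm{Spec}\,R\rightarrow Z'$. By the previous paragraph the image of $F'$ in $C^d\times P$ is contained in $T\times\{p\}$, up to the order of the factors. This is impossible, since that image has dimension $d-1$.
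\end{proof}

\section{Segre numbers and the degree of the sum map}

In this section we prove Theorem \ref{intro-sum}. We introduce an array of non-negative integers which begins with $m$ and ends with $\delta$, and we compare its neighbouring entries by means of the two lemmas above.

We still denote by $x$ the pullback of $x$ to $Y_d$. On a component $F$ of $E_d$ we denote by $h$ the pullback of the hyperplane class of $P$. Thus $h=-{E_d}_{|F}$, and both $x$ and $h$ are nef on $F$.

\begin{definition}
For $1\le a\le g$ and $j\ge0$ we set $d=a+j$ and
\[s(a,j)=(-1)^{a-1}(x^j\cdot E_d^a)=\sum_F\ord_F(E_d)\,(x^j\cdot h^{a-1}\cdot F),\]
where $F$ runs over the components of $E_d$.
\end{definition}

In other words, $s(a,j)$ is the degree with respect to $x$ of the $j$-dimensional part of the Segre class of $\sigma_d^{-1}(0)$ in $C_d$ (\cite[\S4.2]{fulton}). All terms of the sum are non-negative. We also note that
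\begin{equation}\label{support}
(x^j\cdot h^{a-1}\cdot F)\ne0\quad\hbox{implies}\quad\dim\pi(F)\ge j .
\end{equation}

\begin{lemma}\label{boundary}
\emph{(a)} $s(1,0)=m$.

\noindent\emph{(b)} $s(g,j)=\delta$ for all $j\ge0$.

\noindent\emph{(c)} $s(a,a+1)=0$ for $1\le a<g$.
\end{lemma}

\begin{proof}
(a) We have $Y_1=C$ and $E_1=f^{-1}(0)$.

\noindent(b) Let $q_1,\dots,q_j$ be distinct points of $C$. The intersection $X_{q_1}\cdots X_{q_j}$ on $C_{g+j}$ is the cycle $q_1+\cdots+q_j+C_g$, whose direct image in $A$ is $\delta[A]$. Hence the direct image in $\widetilde A$ of the $g$-dimensional class $\pi^*X_{q_1}\cdots\pi^*X_{q_j}$ is $\delta[\widetilde A]$. Since $(-1)^{g-1}(P^g)=1$, the projection formula gives the assertion.

\noindent(c) Otherwise, by (\ref{support}), the fibre $\sigma_{2a+1}^{-1}(0)$ would contain a subvariety of dimension at least $a+1$. Since $a+1\le g$, Lemma \ref{clifford} would give $2a+1\ge2(a+1)$.
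\end{proof}

The next proposition is the main step. Comparing the Segre numbers of an ideal with those of its restriction to a hypersurface is a familiar technique in the local setting (see \cite{gg}). In our situation all the hypersurfaces $X_p$ with $f(p)=0$ give the same restriction, by (\ref{compatible}), so we can add up the resulting formulas.

\begin{proposition}\label{recursion}
For $1\le a<g$ and $0\le j\le a$
\[m\,\bigl(s(a,j)-s(a,j+1)\bigr)\le(a+1-j)\,s(a+1,j).\]
\end{proposition}

\begin{proof}
Let $d=a+j\ge1$. We work on $Y_{d+1}$ and write $E=E_{d+1}$. Let $p\in f^{-1}(0)$. Since $\sigma_d$ is not constant, (\ref{compatible}) shows that $X_p$ is not contained in $\sigma_{d+1}^{-1}(0)$. Hence we have an equality of cycles
\begin{equation}\label{pullback}
\pi^*X_p=\widetilde X_p+\sum_F\ord_F(\pi^*X_p)\,F,
\end{equation}
where $\widetilde X_p$ is the strict transform and $F$ runs over the components of $E$.

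Again by (\ref{compatible}), the birational morphism $\widetilde X_p\rightarrow X_p\cong C_d$ pulls back $\I_d$ to the ideal of the Cartier divisor $E_{|\widetilde X_p}$. So $\widetilde X_p$, like $Y_d$, maps birationally onto the blow-up of $\I_d$, and
\[(-1)^{a-1}(x^j\cdot E^a\cdot\widetilde X_p)=s(a,j).\]
Intersecting (\ref{pullback}) with $(-1)^{a-1}x^j\cdot E^a$ we get
\[s(a,j+1)=s(a,j)-\sum_F\ord_F(\pi^*X_p)\,(x^j\cdot h^a\cdot F).\]
We multiply by $m_p$ and sum over $p\in f^{-1}(0)$. By Lemma \ref{valuation}
\begin{equation}\label{summed}
m\,\bigl(s(a,j)-s(a,j+1)\bigr)\le\sum_Fb(F)\,\ord_F(E)\,(x^j\cdot h^a\cdot F),
\end{equation}
where $b(F)=\sum_{p\in f^{-1}(0)}b_p(F)$.

If the term of $F$ is non-zero then $\dim\pi(F)\ge j$, by (\ref{support}). We apply Lemma \ref{clifford} to $V=\pi(F)\subset C_{d+1}$ and $D_0=\sum_{p\in f^{-1}(0)}b_p(F)p$. Since $j\le g$ we obtain $d+1-b(F)\ge2j$, that is $b(F)\le a+1-j$. Therefore the right hand side of (\ref{summed}) is at most $(a+1-j)\,s(a+1,j)$.
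\end{proof}

\begin{theorem}\label{sum}
$m^g\le(2g-1)!!\;\delta$.
\end{theorem}

\begin{proof}
We consider the polynomials $Q_0(y)=1$ and
\[Q_t(y)=\frac{(y+1)(y+2)\cdots(y+2t)}{2^t\,t!}\qquad(t\ge1).\]
For $t\ge1$ they satisfy
\begin{equation}\label{Q}
Q_t(-1)=0,\qquad Q_t(y)-Q_t(y-1)=(y+1)\,Q_{t-1}(y+1).
\end{equation}
We claim that
\[m^{g-a}s(a,j)\le Q_{g-a}(a-j)\,\delta\qquad\hbox{for $1\le a\le g$ and $0\le j\le a$.}\]
For $a=g$ this is Lemma \ref{boundary}(b). We proceed by descending induction. Let $a<g$ and $t=g-a$. Using in turn Lemma \ref{boundary}(c), Proposition \ref{recursion}, the inductive hypothesis and (\ref{Q}) we have
\begin{eqnarray*}
m^ts(a,j)&=&m^t\sum_{i=j}^a\bigl(s(a,i)-s(a,i+1)\bigr)\\
&\le&\sum_{i=j}^a(a+1-i)\,m^{t-1}s(a+1,i)\\
&\le&\delta\sum_{y=0}^{a-j}(y+1)\,Q_{t-1}(y+1)\>=\>Q_t(a-j)\,\delta .
\end{eqnarray*}
This proves the claim. The theorem is the case $(a,j)=(1,0)$, because $s(1,0)=m$ and
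\[Q_{g-1}(1)=\frac{(2g-1)!}{2^{g-1}(g-1)!}=(2g-1)!!\>.\qedhere\]
\end{proof}

\section{Lower bounds for Seshadri constants}

To pass from Theorem \ref{sum} to Seshadri constants we need the Matsusaka-Ran inequality, in a form which keeps track of $\delta$. The argument is the known one, based on the endomorphism associated to a curve and a polarization (\cite{matsusaka}, \cite{ran}, \cite{deb1}). We include it for completeness.

\begin{proposition}\label{degree}
Let $\Gamma$ be an integral curve through the origin generating $A$, and let $L$ be ample. Then
\[L\cdot\Gamma\ge g\,\bigl(\delta\,\chi(L)\bigr)^{1/g}.\]
\end{proposition}

\begin{proof}
We use $\ell$-adic cohomology, with $\ell$ different from the characteristic and with Tate twists trivialized. Let $H=H^1(A,\mathbb Q_\ell)$ and let $q$ be the alternating form $q(v,v')=\int_Cf^*(v\cup v')$ on $H$. We choose a basis $v_1,\dots,v_{2g}$ of $H$ such that $c_1(L)=\sum_iv_{2i-1}\cup v_{2i}$. Then
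\[L\cdot\Gamma=\sum_iq(v_{2i-1},v_{2i}),\qquad\chi(L)=\int_Av_1\cup\cdots\cup v_{2g}.\]
The sum map $C^g\rightarrow A$ has degree $g!\,\delta$ and pulls back $v\in H$ to $\sum_i\mathrm{pr}_i^*f^*v$. In the expansion of the pullback of $v_1\cup\cdots\cup v_{2g}$, the only non-zero terms are those where each factor of $C^g$ receives exactly two classes. Their integrals add up to $g!$ times the Pfaffian of the matrix $(q(v_i,v_k))$. Thus
\[\delta\,\chi(L)=\Pf\bigl(q(v_i,v_k)\bigr).\]
We regard $c_1(L)$ as a map $H^\vee\rightarrow H$ and $q$ as a map $H\rightarrow H^\vee$. Their composite $\alpha:H^\vee\rightarrow H^\vee$ satisfies
\begin{equation}\label{trace}
|\Tr\alpha|=2\,(L\cdot\Gamma),\qquad|\det\alpha|=\bigl(\delta\,\chi(L)\bigr)^2 .
\end{equation}

Let $\beta=\varphi_\Theta^{-1}\circ\hat u\circ\varphi_L:A\rightarrow J$ and $\psi=u\circ\beta$. On rational Tate modules, up to sign, $\varphi_L$ induces $c_1(L)$ and $\varphi_\Theta^{-1}$ induces the cup product of $C$. Hence $\psi$ induces $\pm\alpha$. Since $u$ is surjective, $\beta$ is finite, so $N=\beta^*\OO_J(\Theta)$ is ample. We have $\varphi_N=\hat\beta\circ\varphi_\Theta\circ\beta=\varphi_L\circ\psi$. Therefore, for all integers $t$,
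\[\chi(L)^2\deg(t+\psi)=\chi(L^t\otimes N)^2 .\]
It follows that the $2g$ roots of the characteristic polynomial of $\psi$ are real and positive. By (\ref{trace}) the proposition is the inequality between their arithmetic and geometric means.
\end{proof}

\begin{theorem}\label{curves}
Under the same hypotheses
\[\frac{L\cdot\Gamma}{\mult_0\Gamma}\ge c_g\,\chi(L)^{1/g}.\]
\end{theorem}

\begin{proof}
Theorem \ref{sum} says that $g\,\delta^{1/g}\ge c_g\,m$. We conclude by Proposition \ref{degree}.
\end{proof}

Stirling's formula gives $c_g\rightarrow\e/2$. We will also use that
\begin{equation}\label{cg}
c_g\ge(4/3)^{1-1/g}\ge2/\sqrt3\qquad\hbox{for $g\ge2$.}
\end{equation}
Indeed, for $g\ge1$ the terms of order at most three in the binomial expansion give
\[\Bigl(1+\frac1g\Bigr)^{g+1}\ge\frac83+\frac{3}{2g}-\frac1{6g^2}\ge\frac43\Bigl(2+\frac1g\Bigr).\]
Hence $c_{g+1}^{g+1}/c_g^g=(1+\frac1g)^{g+1}/(2+\frac1g)\ge4/3$, and (\ref{cg}) follows because $c_1=1$.

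\begin{corollary}\label{optimal}
Let $L$ be an ample line bundle on $A$. Then $\varepsilon(L)\ge\lambda(L)$. If $\varepsilon(L)<\frac2{\sqrt3}\lambda(L)$ then $\varepsilon(L)$ is the least degree of an elliptic curve in $A$. In particular $\varepsilon(L)=\lambda(L)$ if and only if $A$ contains an elliptic curve of degree $\lambda(L)$.
\end{corollary}

\begin{proof}
Let $\Gamma$ be any integral curve through the origin and let $B$ be the abelian subvariety it generates. If $\dim B=1$ then $\Gamma=B$ is smooth and $L\cdot\Gamma=\chi(L_{|B})\ge\lambda(L)$. If $\dim B\ge2$ then Theorem \ref{curves} applied to $B$, together with (\ref{cg}), gives
\[\frac{L\cdot\Gamma}{\mult_0\Gamma}\ge\frac2{\sqrt3}\,\chi(L_{|B})^{1/\dim B}\ge\frac2{\sqrt3}\,\lambda(L).\]
All assertions follow, since the degrees of elliptic curves are integers.
\end{proof}

\begin{example}\label{products}
Let $A$ be a product of $g$ elliptic curves and let $L$ be the $n$-th power of the product principal polarization. Then $\chi(L_{|B})\ge n^{\dim B}$ for all $B$, with equality for the factors. Hence $\varepsilon(L)=\lambda(L)=n$.
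\end{example}

The next corollary is deduced from Theorem \ref{curves} by a finiteness argument, as Ohta's theorem is deduced from (\ref{nakamaye}) in \cite{ohta}.

\begin{corollary}\label{reduction}
If $\varepsilon(L)<c_g\,\chi(L)^{1/g}$ then $\varepsilon(L)=\varepsilon(L_{|B})$ for a proper abelian subvariety $B$.
\end{corollary}

\begin{proof}
We fix $t$ with $\varepsilon(L)<t<c_g\chi(L)^{1/g}$. By Theorem \ref{curves}, every curve through the origin with $L\cdot\Gamma<t\mult_0\Gamma$ generates a proper abelian subvariety $B$ such that $\chi(L_{|B})<t^{\dim B}$. It is enough to show that there are finitely many such $B$, since then $\varepsilon(L)$ is the least of the corresponding numbers $\varepsilon(L_{|B})$.

Let $\iota:B\rightarrow A$ be the inclusion and $n=\chi(L_{|B})^2$. The endomorphism
\[\eta=\iota\circ\bigl(n\,\varphi_{L_{|B}}^{-1}\bigr)\circ\hat\iota\circ\varphi_L\]
has image $B$, is fixed by the Rosati involution $\dagger$, and satisfies $\eta^2=n\eta$. So $\Tr(\eta\eta^\dagger)=2n^2\dim B$ is bounded. This trace form is positive definite on the lattice $\mathrm{End}(A)$ (\cite[\S\S19, 21]{mumford}). Hence there are finitely many possibilities for $\eta$, and therefore for $B$.
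\end{proof}

\section{Curves of minimal genus}

A curve generating a $g$-dimensional abelian variety has geometric genus at least $g$. When equality holds, the fibres of the sum maps are finite unions of complete linear systems. In this section we use their linear structure to replace Theorem \ref{sum} with a more precise count.

We start with a combinatorial lemma. For integers $k$ and $g$ let
\[\Phi(k,g)=\sum_{i=0}^g\binom{\max\{k,0\}}{i},\]
with the convention that this is zero for $g<0$. Pascal's rule gives, for all $k$ and $g$,
\begin{equation}\label{pascal}
\Phi(k,g)\le\Phi(k-1,g)+\Phi(k-1,g-1).
\end{equation}
We write the elements of $\mathbb N^n$ as $D=\sum d_ip_i$, and we set $\deg D=\sum d_i$.

\begin{lemma}\label{count}
Let $g,a$ be integers and let $\rho:\mathbb N^n\rightarrow\mathbb N$ be a bounded function with $\rho(0)=0$. Assume that:

\noindent\emph{(i)} the difference $\rho(D+p_i)-\rho(D)$ is $0$ or $1$, and it is a non-increasing function of the coordinates of $D$ other than $d_i$;

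\noindent\emph{(ii)} $\rho(D)\ge\min\{g,\frac12(\deg D-a)\}$ for all $D$.

\noindent Then there are at least $\Phi(n-a,g)$ elements $D$ such that $\rho(D)=\deg D$.
\end{lemma}

\begin{proof}
If $n=0$ then (ii) forces $g\le0$ or $a\ge0$, so $\Phi(-a,g)\le1$, as required. We argue by induction on $n$.

Let $p=p_n$ and let $\gamma\ge1$ be the least integer such that $\rho(\gamma p)<\gamma$. For $0\le j<\gamma$ we define $\rho_j(D)=\rho(D+jp)-j$ on $\mathbb N^{n-1}$. This function satisfies the hypotheses with $(g,a)$ replaced by $(g-j,a+j)$. For the last value of $j$ we can do better. Since $\rho(\gamma p)=\rho((\gamma-1)p)$, condition (i) gives $\rho(D+(\gamma-1)p)=\rho(D+\gamma p)$ for all $D\in\mathbb N^{n-1}$. Hence $\rho_{\gamma-1}$ satisfies the hypotheses with $(g-\gamma+1,a+\gamma-2)$.

If $\rho_j(D)=\deg D$ then $D+jp$ is one of the elements to be counted. Setting $k=n-a$, we find by induction at least
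\[\sum_{j=0}^{\gamma-2}\Phi(k-1-j,\,g-j)\>+\>\Phi(k-\gamma+1,\,g-\gamma+1)\]
such elements. Applying (\ref{pascal}) $\gamma-1$ times, we see that this number is at least $\Phi(k,g)$.
\end{proof}

\begin{theorem}\label{binomial}
Let $p_1,\dots,p_m$ be distinct points of a smooth projective curve $C$ of genus $g$. The subgroup of the Jacobian generated by the differences $p_i-p_j$ has at least $\sum_{i=0}^g\binom{m-1}i$ elements.
\end{theorem}

\begin{proof}
For an effective divisor $D$ supported on $p_1,\dots,p_{m-1}$ let
\[\rho(D)=g-h^0(\omega_C(-D))=\deg D+1-h^0(D).\]
The difference $\rho(D+p_i)-\rho(D)$ is $1$ if some $1$-form vanishing on $D$ has order exactly $d_i$ at $p_i$, and it is $0$ otherwise. So condition (i) of Lemma \ref{count} holds. Condition (ii) holds with $a=0$: if $D$ is non-special then $\rho(D)=g$, and otherwise $\rho(D)\ge\frac12\deg D$ by Clifford's theorem. Therefore at least $\Phi(m-1,g)$ of these divisors have $h^0(D)=1$.

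Their classes $D-(\deg D)p_m$ are distinct. Indeed, suppose that $D$ and $D'$ give the same class and that $k=\deg D-\deg D'\ge0$. Then $D$ is linearly equivalent to $D'+kp_m$, hence equal to it. So $k=0$ and $D=D'$.
\end{proof}

\begin{corollary}\label{elog2}
Assume that the characteristic is zero. Let $\Gamma$ be an integral curve of geometric genus $g$ generating $A$, with multiplicity $m\ge1$ at the origin. Then $\delta\ge\Phi(m-1,g)$, and for every ample line bundle $L$
\[\frac{L\cdot\Gamma}m\ge(4g)^{-1/g}(\e\log2)\,\chi(L)^{1/g}.\]
\end{corollary}

\begin{proof}
The homomorphism $u:J\rightarrow A$ is an \'etale isogeny. Its degree is $\delta$, because $C_g\rightarrow J$ is birational. In particular $f$ is unramified, so $f^{-1}(0)$ consists of $m$ distinct points. Their differences lie in $\ker u$, and Theorem \ref{binomial} gives the first assertion.

By Proposition \ref{degree} it remains to bound $g\,\delta^{1/g}/m$ from below. If $m\le2g+1$ then $\Phi(m-1,g)\ge2^{m-2}$. The minimum of $2^y/y$ for $y>0$ is $\e\log2$, so
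\[\frac{g\,\delta^{1/g}}m\ge4^{-1/g}\,\frac{2^{m/g}}{m/g}\ge4^{-1/g}\,\e\log2 .\]
If $m>2g+1$ we use that $\binom mg/m^g$ is non-decreasing in $m$:
\[\Phi(m-1,g)\ge\binom mg\ge\Bigl(\frac m{2g}\Bigr)^g\binom{2g}g\ge\Bigl(\frac{2m}g\Bigr)^g\frac1{2g+1}\>.\]
Thus $g\,\delta^{1/g}/m\ge2\,(2g+1)^{-1/g}$. This is enough, since $2>\e\log2$.
\end{proof}

\begin{example}\label{hyperelliptic}
Let $C$ be a complex hyperelliptic curve of genus $g\ge2$ with simple Jacobian $J$. Such curves exist in every genus (see e.g. \cite{zarhin}). Let $p_1,\dots,p_m$ be distinct Weierstrass points, with $m\le2g+1$. Their differences generate a subgroup $G\cong(\mathbb Z/2\mathbb Z)^{m-1}$ of $J$. In particular Theorem \ref{binomial} is an equality for $m\le g+1$.

Let $u:J\rightarrow A=J/G$ be the quotient. Multiplication by $2$ on $J$ factors as $v\circ u$, where $v:A\rightarrow J$ is an isogeny of degree $2^{2g-m+1}$. Let $L=v^*\OO_J(\Theta)$. Then $\chi(L)=2^{2g-m+1}$, and $u^*L$ is numerically equivalent to $4\Theta$. The map $f:C\rightarrow A$, $p\mapsto u(p-p_1)$, sends $p_1,\dots,p_m$ to the origin, and $\deg f^*L=4g$. Therefore
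\[\varepsilon(L)\le\frac{\deg f^*L}{\deg f^{-1}(0)}\le\frac{4g}m=\frac gm\,2^{(m-1)/g}\,\chi(L)^{1/g}.\]
We choose $m=\lceil g/\log2\rceil$, which is at most $2g+1$. Then $g/m\le\log2$ and $2^{(m-1)/g}<\e$. So $A$ is simple and
\[\varepsilon(L)<(\e\log2)\,\chi(L)^{1/g}.\]
The curve $f(C)$ generates $A$ and is dominated by $C$, so it has geometric genus $g$. Hence Corollary \ref{elog2} is asymptotically sharp.
\end{example}

\begin{remark}\label{open}
We do not know whether $\delta\ge\sum_{i=0}^g\binom{m-1}i$ holds for generating curves of arbitrary genus. For $g=2$ it reads $(\Gamma^2)\ge m(m-1)+2$, and it follows from the adjunction formula. If it holds for all $g$, the proof of Corollary \ref{elog2} and Example \ref{hyperelliptic} show that the best constant in Theorem \ref{main}(1) tends to $\e\log2$.
\end{remark}

\end{document}
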